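\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Stretched-exponential gaps between\\ finite degrees of ambiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite automaton is $d$-ambiguous if no word has more than $d$ accepting runs. We show that, for every fixed $d\geq 1$, there are $d+1$ unambiguous automata with $n$ states such that every $d$-ambiguous automaton for the union of their languages has at least $2^{n^{1/6-o(1)}}$ states. Hence each additional accepting run can save a stretched-exponential number of states. For $d=1$, the best previous bound was quasipolynomial, and two-party communication complexity cannot give more. The same bound holds for separating two disjoint languages by an unambiguous automaton. The proof turns a many-player version of Yannakakis' protocol into a construction of automata, which resembles that of Aprile and Faenza for extended formulations.
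\end{abstract}

\section{Introduction}\label{sec:intro}

Nondeterministic finite automata (NFAs) can be exponentially smaller than deterministic ones, but basic questions about them, such as equivalence, are PSPACE-complete. A classical compromise is to limit the number of accepting runs. An NFA is \emph{$d$-ambiguous} if it has at most $d$ accepting runs on each word, and it is \emph{unambiguous}, or a \emph{UFA}, if $d=1$. For fixed $d$, equivalence and inclusion of such automata can be decided in polynomial time~\cite{SH}. How many states it costs to lower the ambiguity is a long-studied question, see e.g.~\cite{Col,HSKKS,RI}.

When the ambiguity is allowed to grow, the cost is known to be exponential. Leung~\cite{L98} separated exponential from polynomial ambiguity, measured in the length of the word, and Hromkovi\v{c} and Schnitger~\cite{HS} separated the degrees of polynomial ambiguity. Leung~\cite{L05} also separated finitely ambiguous automata from UFAs, with an ambiguity that grows with the number of states.

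Much less is known about two \emph{fixed} levels, for which the rank method of~\cite{HSKKS} gives only polynomial gaps. The first case is the union of two $n$-state UFAs, which is recognized by a $2$-ambiguous automaton with $2n$ states. It is also recognized by a UFA with $\mathrm{poly}(n)2^{n/2}$ states~\cite{IK,JJS}. G\"o\"os, Kiefer and Yuan~\cite{GKY} proved that $n^{\tilde\Omega(\log n)}$ states may be needed. They also refuted a conjecture of Colcombet~\cite{Col} by showing that a UFA separating two disjoint $n$-state NFAs may need $n^{\Omega(\log n)}$ states. They left open the gaps between these quasipolynomial bounds and the exponential upper bounds. To our knowledge, no larger gap has been shown between any two fixed levels.

\smallskip

In this paper, we approach these questions through the very result that blocks the known method. The bounds of~\cite{GKY} come from cutting the word in two and studying the resulting communication problem. For a UFA this is an instance of the clique versus stable set problem, which Yannakakis~\cite{Yan} solved with $O(\log^2 n)$ bits. A single cut therefore cannot prove more than $n^{O(\log n)}$. Aprile and Faenza~\cite{AF} showed that this protocol can be read as an explicit \emph{construction}. Each leaf is named by the few vertices sent, so the leaves can be listed without going through all inputs. Simple relaxations attached to them are then combined by intersections and convex hulls into an extended formulation. Our construction for automata resembles theirs, with products in place of intersections and disjoint unions in place of convex hulls. The construction turns an automaton that is too small into an object that cannot exist.

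\smallskip

\noindent{\bf Our results.} We first show that a $d$-ambiguous automaton for the statement ``one of $d+1$ consecutive words belongs to $L$'' yields an NFA of quasipolynomial size that certifies \emph{non}-membership in $L$ (Theorem~\ref{thm:general}). We then give a language $L$ with a small UFA for which no small NFA certifies non-membership, even on a tiny fraction of the inputs (Theorem~\ref{thm:dense}). Together, they give $d+1$ UFAs with $n$ states over the binary alphabet such that every $d$-ambiguous automaton for their union has at least
\[
2^{\,n^{1/6-o(1)}/d^{3/2}}
\]
states (Theorem~\ref{thm:main}). Thus any two consecutive finite levels of ambiguity are separated by a stretched-exponential gap. For $d=1$, the state complexity of the union of UFAs is $2^{n^{\Theta(1)}}$, and so is that of separating two disjoint NFAs by a UFA. We do not determine the optimal exponent, and our languages come from a probabilistic argument.

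\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, except for $\ln$. We write $[M]=\{1,\dots,M\}$ and $a_+=\max(a,0)$.

\medskip

\noindent{\bf Automata.} An NFA has a finite set $Q$ of states, sets of initial and final states, and transitions labelled by letters of an alphabet $\Sigma$. A run is accepting if it goes from an initial to a final state. Deterministic automata may have missing transitions. For a word $x$, let
\[
\Delta(x)=\{(p,q)\in Q\times Q:\ \text{some run on $x$ goes from $p$ to $q$}\}.
\]
For $\Gamma\subseteq Q\times Q$, the language $\{x:\Gamma\subseteq\Delta(x)\}$ is recognized by the product of $|\Gamma|$ copies of the automaton $\calA$, where the copy for $(p,q)$ starts in $p$ and must end in $q$. We denote this product by $\calA_\Gamma$. It has $|Q|^{|\Gamma|}$ states. For $\Gamma=\emptyset$ it has one state and accepts every word.

\medskip

\noindent{\bf Cliques and stable sets.} Let $\calA$ be a UFA. Let $S(x)$ be the set of states reached from an initial state by the word $x$, and $C(z)$ the set of states from which the word $z$ leads to a final state. Then $xz$ is accepted if and only if $S(x)\cap C(z)\neq\emptyset$. Join two distinct states by an edge if they lie in a common set $C(z)$. Each $C(z)$ is a clique of this graph, and each $S(x)$ is a stable set because $\calA$ is unambiguous.

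\begin{thm}[\cite{Yan}]\label{thm:yan}
For every graph on $n$ vertices, there is a deterministic protocol of complexity $O(\log^2n)$ that decides whether a clique, given to one player, meets a stable set, given to the other.
\end{thm}

Running this protocol $d+1$ times shows that, for a union of $d+1$ UFAs with $n$ states, the accepted pairs $(x,z)$ can be partitioned into $n^{O(d\log n)}$ rectangles. This is the obstacle mentioned in Section~\ref{sec:intro}. We will use the idea of the protocol rather than its statement.

\medskip

\noindent{\bf Concentration.} Besides the Chernoff bound, we need the bounded differences inequality.

\begin{thm}[\cite{McD}]\label{thm:mcd}
Let $f$ be a real function of finitely many independent random variables, such that changing the $v$-th variable changes $f$ by at most $c_v$. Then, for $\eta>0$,
\[
\Pr[f\leq \mathbb{E}f-\eta]\leq \exp\Big(-2\eta^2\big/\sum\nolimits_v c_v^2\Big).
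\]
\end{thm}

\section{A general approach}\label{sec:general}

In this section we extract certificates of non-membership from an automaton of low ambiguity. We first describe the case $d=1$ informally.

Suppose that a UFA with $s$ states accepts $xz$ whenever $x\in L$ or $z\in L$, and take a rejected word $xz$. Then $S(x)$ and $C(z)$ are disjoint. Either some vertex of $S(x)$ is adjacent to half of $C(z)$, or some vertex of $C(z)$ is non-adjacent to half of $S(x)$. We record this vertex, discard the corresponding half and repeat, as in Yannakakis' protocol. Say that $C(z)$ runs out first. Then $O(\log s)$ vertices of $S(x)$ have neighborhoods that cover $C(z)$.

These few vertices prove that $x\notin L$. Indeed, for $x'\in L$ the stable set $S(x')$ meets $C(z)$, so it cannot contain all of them. Moreover, a product of $O(\log s)$ copies of the automaton can check that they are all reached. Taking the union over all such lists gives the NFA we want.

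\smallskip

For general $d$ we need $d+1$ players, and the graph is replaced by a labelling of tuples. For two players, the next lemma is the usual argument for small dominating sets in tournaments. A weighted version for cliques and stable sets is used in~\cite{BLT}. Losing a factor equal to the number of players is also standard in multiparty communication, see e.g.~\cite{DKW}.

\begin{lem}\label{lem:halving}
Let $M\geq2$, and let $V_1,\dots,V_M$ be sets of size at most $\nu$, where $\nu\geq1$. Suppose that each tuple of $V_1\times\dots\times V_M$ has a label in $[M]$. Then there are an index $i$ and a list of at most $M\ln \nu+1$ tuples of $\prod_{j\neq i}V_j$ such that every element of $V_i$ completes some tuple of the list to a tuple with label $i$.
\end{lem}

\begin{proof}
We maintain subsets $V_j'\subseteq V_j$, initially equal to $V_j$, and $M$ lists, initially empty. While all $V'_j$ are non-empty, we do the following. Some label $i$ appears on at least a $1/M$ fraction of $\prod_j V_j'$. By averaging, some tuple of $\prod_{j\neq i}V_j'$ is completed to a tuple with label $i$ by at least $|V_i'|/M$ elements of $V_i'$. We add this tuple to the $i$-th list and delete those elements from $V_i'$.

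At the end some $V_i'$ is empty, and the $i$-th list has the required property. Suppose that it has $h\geq1$ entries. Before the last of them was added, we had $1\leq|V_i'|\leq \nu(1-1/M)^{h-1}\leq \nu e^{-(h-1)/M}$. Hence $h\leq M\ln \nu+1$.
\end{proof}

The construction is as follows. Note that it does not require $\calA$ to recognize a prescribed language exactly.

\begin{thm}\label{thm:general}
Let $d\geq1$, $M=d+1$ and $L\subseteq E\subseteq\Sigma^*$. Let $\calA$ be a $d$-ambiguous NFA with $s\geq2$ states that accepts $x_1\cdots x_M$ whenever all the $x_i$ are in $E$ and at least one is in $L$. Then there is an NFA $\calB$ with at most $2^{4M^3\log^2s}$ states such that:
\begin{enumerate}
\item[(i)] $\calB$ accepts no word of $L$;
\item[(ii)] if $x_1,\dots,x_M\in E$ and $\calA$ rejects $x_1\cdots x_M$, then $\calB$ accepts at least one $x_i$.
\end{enumerate}
\end{thm}

\begin{proof}
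Let $r=\lfloor M^3\log s\rfloor$. Call $\Gamma\subseteq Q\times Q$ \emph{safe} if $\calA_\Gamma$ accepts no word of $L$. Let $\calB$ be the disjoint union of the automata $\calA_\Gamma$ over all safe $\Gamma$ with $|\Gamma|\leq r$. Then (i) holds, and the number of states is at most $\sum_{j=0}^r s^{2j}s^j\leq s^{4r}\leq 2^{4M^3\log^2 s}$.

To prove (ii), fix $x_1,\dots,x_M\in E$ whose concatenation is rejected. A \emph{route} is a sequence of states $\rho=(q_0,\dots,q_M)$ with $q_0$ initial and $q_M$ final. Its $i$-th \emph{leg} is $\rho[i]=(q_{i-1},q_i)$. Let
\[
V_i=\{\rho:\ \rho[j]\in\Delta(x_j)\text{ for all }j\neq i\}.
\]
The sets $V_1,\dots,V_M$ are pairwise disjoint, since a route in two of them would give an accepting run on $x_1\cdots x_M$. Each has size at most $s^{M+1}$.

Consider a tuple $(\rho_1,\dots,\rho_M)\in V_1\times\dots\times V_M$. We claim that, for some $i$,
\begin{equation}\label{eq:conflict}
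\text{no word $x$ satisfies }\{\rho_1[i],\dots,\rho_M[i]\}\subseteq\Delta(x).
\end{equation}
Otherwise, choose such a word $x_i'$ for every $i$. For each $j$, the word $x_1'\cdots x_M'$ has an accepting run that is in the states of $\rho_j$ at the boundaries of the $M$ factors. The routes are distinct, so these are $d+1$ distinct accepting runs, a contradiction. We label the tuple with an index $i$ satisfying~\eqref{eq:conflict}.

Apply Lemma~\ref{lem:halving} to obtain an index $i$ and a list. Let $\Gamma$ be the set of $i$-th legs of all routes that appear in the list. These routes belong to sets $V_j$ with $j\neq i$, hence $\Gamma\subseteq\Delta(x_i)$. Moreover,
\[
|\Gamma|\leq (M-1)\big(M(M+1)\ln s+1\big)\leq M^3\ln s+M-1\leq M^3\log s.
\]

It remains to show that $\Gamma$ is safe, since then $\calB$ accepts $x_i$. Suppose that $\Gamma\subseteq\Delta(x)$ for some $x\in L$. The word $x_1\cdots x_{i-1}\,x\,x_{i+1}\cdots x_M$ is accepted by $\calA$. An accepting run on it gives a route $\rho\in V_i$ with $\rho[i]\in\Delta(x)$. By the choice of the list, $\rho$ completes one of its entries to a tuple with label $i$. But the $i$-th legs of this tuple all lie in $\Gamma\cup\{\rho[i]\}\subseteq\Delta(x)$, contradicting~\eqref{eq:conflict}.
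\end{proof}

Like the formulations of~\cite{AF}, the automaton $\calB$ can be written down without going through the inputs of the protocol. If $L$ is given by an NFA, testing whether $\Gamma$ is safe is an emptiness test on a product automaton. So $\calB$ can be computed in time polynomial in the size of the input and in the bound of Theorem~\ref{thm:general}.

\subsection{Applications}

\noindent{\bf Complements from unions.} Theorem~\ref{thm:general} shows that, up to a quasipolynomial loss, taking a union with little ambiguity is at least as hard as complementing. An analogous statement for approximate conical juntas and $d=1$ is proved in~\cite{GKY} by linear programming duality.

\begin{cor}\label{cor:complement}
Let $L\subseteq\Sigma^*$ and $\#\notin\Sigma$. Suppose that the language
\[
\{x_1\#\cdots x_{d+1}\#:\ x_1,\dots,x_{d+1}\in\Sigma^*,\ x_i\in L\text{ for some }i\}
\]
has a $d$-ambiguous NFA with $s\geq2$ states. Then $\Sigma^*\setminus L$ has an NFA with at most $2^{4(d+1)^3\log^2s}$ states.
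\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:general} to $L\#\subseteq\Sigma^*\#$. If $x\in\Sigma^*\setminus L$, then $(x\#)^{d+1}$ is rejected, so $\calB$ accepts $x\#$. If $x\in L$, it does not. Now take as final states those with a $\#$-transition to a final state of $\calB$, and delete all $\#$-transitions.
\end{proof}

The lower bounds for complementation in~\cite{GKY,Ras} are at most quasipolynomial, so they do not survive this loss. In the next section we prove a bound that does, in the robust form needed for separation.

\section{A direct lower bound}\label{sec:direct}

The hard language is a disjoint union of simple languages, each described by a conjunction of literals. Any two conjunctions contradict each other somewhere, but the contradictions are spread thinly over many blocks of the input. An NFA that certifies non-membership must rule out all the conjunctions, one block at a time. We show that it cannot keep track of those it has already ruled out.

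\medskip

\noindent{\bf The terms.} Throughout this section, $k$ is a sufficiently large integer, and
\[
T=2^{k^2},\qquad W=2^kT,\qquad z=2^{-3k}T,\qquad m=2^{-8k}T.
\]
There are $WT$ Boolean variables, divided into $W$ \emph{blocks} of size $T$. A \emph{term} is a conjunction of $W$ literals, one from each block. For a term $u$ and a set $Z$ of variables, $|u\cap Z|$ denotes the number of variables of $u$ that lie in $Z$.

\begin{lem}\label{lem:terms}
There is a family of $2T^2$ terms such that:
\begin{enumerate}
\item[(i)] any two terms contain a pair of opposite literals;
\item[(ii)] every variable occurs in at most $4T$ terms;
\item[(iii)] $\sum_u(|u\cap Z|-k)_+\leq k|Z|$ for every set $Z$ of at most $z$ variables.
\end{enumerate}
\end{lem}

\begin{proof}
For each term and each block, choose one of the $2T$ literals of the block, independently and uniformly. Property (i) fails with probability at most $2T^4(1-1/(2T))^W\leq 2T^4e^{-2^{k-1}}$. By the Chernoff bound, (ii) fails with probability at most $WTe^{-2T/3}$.

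For (iii), let $\lambda=T/z=2^{3k}$, so that $\lambda^k=T^3$. Fix $Z$ with $1\leq|Z|\leq z$. For each $u$, the number $|u\cap Z|$ is a sum of independent Bernoulli variables whose means add up to $|Z|/T\leq1/\lambda$. Hence $\Pr[|u\cap Z|\geq j]\leq\lambda^{-j}/j!$, and
\[
\mathbb{E}\,\lambda^{(|u\cap Z|-k)_+}\leq 1+\sum_{j>k}\frac{\lambda^{j-k}\lambda^{-j}}{j!}\leq1+T^{-3}.
\]
The product of these expectations over all terms is at most $e$. By independence and Markov's inequality, $Z$ violates (iii) with probability at most $e\lambda^{-k|Z|}=eT^{-3|Z|}$. Summing over $Z$ gives at most $e\sum_{a\geq1}(WT)^aT^{-3a}=e\sum_{a\geq1}(2^k/T)^a$. All three failure probabilities tend to $0$ as $k$ grows.
\end{proof}

We fix such a family and split it into two halves $U$ and $U'$, with $T^2$ terms each.

\medskip

\noindent{\bf The languages.} Number the variables of each block by \emph{addresses} in $\{0,1\}^{k^2}$. A \emph{record} is a word $0ab$, where $a$ is an address and the bit $b$ is its \emph{value}. A \emph{line} is a sequence of records followed by the letter $1$. A \emph{table} is a concatenation of $W$ lines. The set $\calT$ of tables is prefix-free, so a concatenation of tables splits into tables in only one way.

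A table \emph{satisfies} a term $u$ if the following holds for every $i\in[W]$: the $i$-th line has a record with the address of the $i$-th variable of $u$, and the value of the first such record makes the $i$-th literal of $u$ true. Let $L$ be the set of tables that satisfy a term of $U$, and define $L'$ in the same way from $U'$. By Lemma~\ref{lem:terms}(i), no table satisfies two terms. In particular $L\cap L'=\emptyset$.

\begin{obs}\label{obs:size}
Let $\sigma=4W(k^2+2)+1$. Then $\calT$ has a deterministic automaton with at most $\sigma$ states, and each of $L,L'$ has a UFA with at most $T^2\sigma$ states.
\end{obs}

\begin{proof}
To recognize $\calT$, it suffices to store the number of the current line and the position in the current record, and to have one final state. To check a fixed term we add two bits. One says whether the relevant address has already appeared in this line, and the other whether the current address agrees with it so far. The disjoint union of these automata over $U$, or over $U'$, is unambiguous.
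\end{proof}

For an assignment $y$ of the $WT$ variables, let $w(y)$ be the table whose $i$-th line lists all variables of the $i$-th block, in order, with their values under $y$. It satisfies a term exactly when $y$ does.

\medskip

\noindent{\bf A sieve.} We now define a procedure that follows a sequence of splits of $U$, while keeping many terms that agree with $y$ on all variables inspected so far. A variable is inspected when it becomes frequent among the remaining terms. This is modelled on the way heavy coordinates are fixed in lifting theorems~\cite{GPW,RM}. Let
\[
D=\log W=k^2+k,\qquad \theta=2^{4k}/T,\qquad \eps=1/(4D).
\]
We may assume that $2^k\geq16kD^2$. The \emph{$Z$-weight} of a set $R$ of terms is $\sum_{u\in R}2^{|u\cap Z|}$.

The input is an assignment $y$ and sets $Y_1,\dots,Y_D\subseteq U$. We start from $R_0=U$ and $Z_0=\emptyset$. Round $j=1,\dots,D$ consists of three steps.
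\begin{enumerate}
\item Let $R$ be the one of $R_{j-1}\cap Y_j$ and $R_{j-1}\setminus Y_j$ with larger $Z_{j-1}$-weight, the first in case of a tie. Let $\Phi$ be this weight.
\item Let $H$ be the set of variables outside $Z_{j-1}$ that occur in more than $\theta\Phi/2$ terms of $R$. Set $Z_j=Z_{j-1}\cup H$.
\item Let $R_j$ be the set of terms $u\in R$ such that $|u\cap Z_j|\leq k$ and all literals of $u$ on $H$ are true under $y$.
\end{enumerate}
The first $j$ rounds depend only on $Y_1,\dots,Y_j$ and on the values of $y$ on $Z_j$. Each term of $R_j$ has at most $k$ variables in $Z_j$, and its literals on them are true. We say that $y$ is \emph{good} for $(Y_1,\dots,Y_D)$ if, for every $i\in[W]$, some term of $R_D$ has its $i$-th literal true under $y$.

\begin{lem}\label{lem:sieve}
For fixed $Y_1,\dots,Y_D$, a uniformly random $y$ fails to be good with probability at most $2^{-2^km}$.
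\end{lem}

\begin{proof}
Let $\Phi_j$ be the $Z_j$-weight of $R_j$. We show that, with high probability, the following hold for all $j$:
\begin{enumerate}
\item[(a)] $\Phi_j\geq T^2\,2^{-j}(1-2\eps)^j$;
\item[(b)] $|Z_j|\leq4kj/\theta$;
\item[(c)] every variable outside $Z_j$ occurs in at most $\theta\Phi_j$ terms of $R_j$.
\end{enumerate}
They hold for $j=0$ by Lemma~\ref{lem:terms}(ii). Condition on the outcome of the first $j-1$ rounds, and assume that they hold for $j-1$. This fixes $R$, $\Phi$ and $H$, while the variables outside $Z_{j-1}$ remain independent and uniform. Since $(1-2\eps)^D\geq1/2$, we have
\begin{equation}\label{eq:phi}
\Phi\geq\Phi_{j-1}/2\geq T^2/(2W)=2^{-k-1}T\geq z.
\end{equation}
Note also that $|R|\leq\Phi$, and that $4kD/\theta=4kD2^{-k}z\leq z$.

We first bound $|H|$. Suppose that $H$ has a subset $H'$ of size $4k/\theta$, which is an integer. By the definition of $H$, we have $\sum_{u\in R}|u\cap H'|>|H'|\theta\Phi/2=2k\Phi$. By Lemma~\ref{lem:terms}(iii) and~\eqref{eq:phi}, the same sum is at most $k|R|+k|H'|\leq k\Phi+kz\leq2k\Phi$, a contradiction. Hence (b) holds, and $|Z_j|\leq z$.

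Next, let $R^-=\{u\in R:|u\cap Z_j|\leq k\}$. By Lemma~\ref{lem:terms}(iii), at most $kz$ terms of $R$ are not in $R^-$, and each has $Z_{j-1}$-weight at most $2^k$. As $8kD\leq2^k$, their total weight is at most $k2^kz\leq\eps2^{-k-1}T\leq\eps\Phi$. A term $u\in R^-$ enters $R_j$ with probability $2^{-|u\cap H|}$, and in that case its weight is multiplied by $2^{|u\cap H|}$. Therefore
\[
\mathbb{E}\,\Phi_j\geq(1-\eps)\Phi.
\]

For $v\in H$, let $d_v$ be the number of terms of $R^-$ that contain $v$. Changing the value of $v$ changes $\Phi_j$ by at most $c_v=2^kd_v$. By (c) for $j-1$, we have $d_v\leq\theta\Phi_{j-1}\leq2\theta\Phi$. Moreover, $\sum_{v\in H}d_v\leq k|R^-|\leq k\Phi$. Thus $\sum_vc_v^2\leq2k4^k\theta\Phi^2$, and Theorem~\ref{thm:mcd} gives
\[
\Pr[\Phi_j<(1-2\eps)\Phi]\leq\exp\Big(-\frac{\eps^2}{k4^k\theta}\Big)=\exp\Big(-\frac{T}{16kD^2\,2^{6k}}\Big)\leq e^{-2^km}.
\]
(If $H$ is empty, then $\Phi_j$ is constant and the probability is $0$.) Suppose that $\Phi_j\geq(1-2\eps)\Phi$. Then (a) holds. So does (c), because a variable outside $Z_j$ occurs in at most $\theta\Phi/2\leq\theta\Phi_j$ terms of $R$.

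Finally, condition on all $D$ rounds, assume (a)--(c) for $j=D$, and fix $i\in[W]$. If the $i$-th variable of some term of $R_D$ lies in $Z_D$, then the corresponding literal is true. Otherwise, (c) and $|R_D|\geq2^{-k}\Phi_D>0$ show that the terms of $R_D$ use at least $2^{-k}/\theta=2^{3k}m$ distinct variables of the $i$-th block, all outside $Z_D$. Choose one term for each of these variables. Their $i$-th literals are all false with probability at most $2^{-2^{3k}m}$.

Altogether, the failure probability is at most $De^{-2^km}+W2^{-2^{3k}m}$. This is at most $2^{-2^km}$ for large $k$.
\end{proof}

\noindent{\bf Automata that accept many tables.} Only a fraction $T^22^{-W}$ of the words $w(y)$ belongs to $L$. Nevertheless, a small NFA cannot avoid them.

\begin{thm}\label{thm:dense}
Let $\calB$ be an NFA with at most $2^m$ states that accepts $w(y)$ for at least a $2^{-m}$ fraction of the assignments $y$. Then $\calB$ accepts a word of $L$, and also a word of $L'$.
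\end{thm}

\begin{proof}
The halves $U$ and $U'$ play symmetric roles, so we only treat $L$. For a state $q$ and $0\leq i\leq W$, let $X(q,i)$ be the set of terms $u\in U$ with the following property. There is an assignment $y^*$ that makes the first $i$ literals of $u$ true, and such that the first $i$ lines of $w(y^*)$ lead from an initial state to $q$.

There are at most $2^m(W+1)\leq2^{2m}$ such sets, hence at most $2^{2mD}$ sequences of $D$ of them. By Lemma~\ref{lem:sieve}, the fraction of assignments that fail to be good for some such sequence is at most $2^{(2D-2^k)m}<2^{-m}$. So there is an assignment $y$ that is good for all these sequences and such that $w(y)$ is accepted.

Take an accepting run on $w(y)$. Let $q_i$ be its state after $i$ lines, and let $X_i=X(q_i,i)$. Then $X_0=U$. If $X_W\neq\emptyset$, then $\calB$ accepts a word of $L$ and we are done. Assume by contradiction that $X_W=\emptyset$.

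We run the sieve on $y$, choosing the sets $Y_j$ by binary search. After round $j$ we keep integers $a<b$ such that
\[
b-a=W/2^j\qquad\text{and}\qquad R_j\subseteq X_a\setminus X_b.
\]
For $j=0$ we take $a=0$ and $b=W$. For the next round, let $c=(a+b)/2$ and $Y_{j+1}=X_c$. If the sieve keeps $R_j\cap X_c$, we replace $a$ by $c$. Otherwise we replace $b$ by $c$. In both cases the invariant is preserved.

After $D$ rounds we have $R_D\subseteq X_{b-1}\setminus X_b$. Since $y$ is good for the sequence we have chosen, some $u\in R_D$ has its $b$-th literal true under $y$. Take an assignment $y^*$ witnessing $u\in X_{b-1}$, and replace its $b$-th block by that of $y$. The $b$-th line of $w(y)$ leads from $q_{b-1}$ to $q_b$, so the new assignment witnesses $u\in X_b$. This is a contradiction.
\end{proof}

\section{Lower bounds for union, disambiguation and separation}\label{sec:main}

We now combine the two previous sections. It is convenient to prove a single statement about separation, from which the others follow.

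\begin{thm}\label{thm:main}
For every sufficiently large $n$ and every integer $d$ with $1\leq d\leq n^{1/9}$, there are languages $K_1,\dots,K_{d+1},K'\subseteq\{0,1\}^*$ such that:
\begin{enumerate}
\item[(i)] each $K_i$ has a UFA with at most $n$ states, and $K'$ has a UFA with at most $(d+1)n$ states;
\item[(ii)] $K'$ is disjoint from $K=K_1\cup\dots\cup K_{d+1}$;
\item[(iii)] if a $d$-ambiguous NFA with $s$ states accepts every word of $K$ and no word of $K'$, then
\[
\log s\geq\frac{n^{1/6}}{d^{3/2}\,2^{4\sqrt{\log n}}}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $k$ be the largest integer with $2^{3k^2+2k}\leq n$, so that $n<2^{3k^2+8k+5}$. We use the notation of Section~\ref{sec:direct}. Let $M=d+1$, and note that $M\leq T^2$. Define
\[
K_i=\calT^{\,i-1}\,L\,\calT^{\,M-i}\quad(i\in[M]),\qquad K'=(L')^M.
\]
To concatenate the automata of Observation~\ref{obs:size}, we redirect each transition into a final state of one automaton to all initial states of the next. The result is unambiguous because $\calT$ is prefix-free. For $K_i$ it has at most $(T^2+M)\sigma\leq2T^2\sigma\leq2^{3k^2+2k}\leq n$ states, and for $K'$ at most $MT^2\sigma\leq Mn$. This proves (i). Part (ii) follows from $L\cap L'=\emptyset$ and the uniqueness of the splitting into tables.

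Let $\calA$ be as in (iii). The words of $K$ contain both letters, so a one-state automaton accepting them would accept every word. Hence $s\geq2$. We claim that
\begin{equation}\label{eq:claim}
4M^3\log^2s>m.
\end{equation}
Assume the contrary. Then also $2s^{M+1}\leq2^m$ and $2M\leq2^m$. Let $y_1,\dots,y_M$ be independent, uniformly random assignments, and let $p$ be the probability that $\calA$ accepts $w(y_1)\cdots w(y_M)$.

Assume first that $p\geq1/2$. There are at most $s^{M+1}$ routes, in the sense of the proof of Theorem~\ref{thm:general}. Hence some route $\rho$ satisfies
\[
\prod_{i=1}^M\Pr\big[\rho[i]\in\Delta(w(y_i))\big]\geq\frac1{2s^{M+1}}\geq2^{-m}.
\]
Every factor is then at least $2^{-m}$. Theorem~\ref{thm:dense}, applied to the $s$-state automaton $\calA_{\{\rho[i]\}}$, gives a word $x_i\in L'$ with $\rho[i]\in\Delta(x_i)$. Thus $\calA$ accepts $x_1\cdots x_M\in K'$, a contradiction.

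Now assume that $p<1/2$. Apply Theorem~\ref{thm:general} with $E=\calT$. It gives an NFA $\calB$ with at most $2^m$ states that accepts no word of $L$, and that accepts some $w(y_i)$ with probability more than $1/2$. So $\calB$ accepts $w(y)$ for at least a $1/(2M)\geq2^{-m}$ fraction of the assignments $y$. This contradicts Theorem~\ref{thm:dense}, and~\eqref{eq:claim} follows.

Since $M\leq2d$ and $2^{k^2/2}>n^{1/6}2^{-(8k+5)/6}$, we obtain for large $k$ that
\[
\log s>\frac{2^{k^2/2-4k}}{2M^{3/2}}\geq\frac{n^{1/6}}{d^{3/2}\,2^{6k}}.
\]
Finally, $3k^2\leq\log n$ gives $6k\leq4\sqrt{\log n}$.
\end{proof}

\begin{cor}\label{cor:final}
Over the binary alphabet, each of the following requires at least $2^{n^{1/6-o(1)}}$ states in the worst case:
\begin{enumerate}
\item[(i)] a UFA for the union of the languages of two $n$-state UFAs;
\item[(ii)] for any fixed $d\geq1$, a $d$-ambiguous NFA equivalent to a $(d+1)$-ambiguous NFA with $n$ states;
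\item[(iii)] a UFA that accepts every word of one $n$-state NFA and no word of another, given that their languages are disjoint.
\end{enumerate}
\end{cor}

\begin{proof}
An automaton that recognizes $K$ satisfies the hypothesis of Theorem~\ref{thm:main}(iii), so the case $d=1$ gives (i). The disjoint union of the UFAs for $K_1,\dots,K_{d+1}$ is $(d+1)$-ambiguous. Applying the theorem with $\lfloor n/(d+1)\rfloor$ in place of $n$ therefore gives (ii) and, for $d=1$, also (iii).
\end{proof}

The subset construction gives an upper bound of $2^{O(n)}$ in all three cases, so each of these state complexities is $2^{n^{\Theta(1)}}$. We remark that the two languages in (iii) are not complements of each other. For complementary languages, our argument does not improve the bound $n^{\Omega(\log n)}$ of~\cite{GKY}.

\end{document}
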